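\documentclass[a4paper,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ord}{ord}

\title[High-degree rational curves on Fano threefolds]{Hilbert schemes of high-degree rational curves on prime Fano threefolds are of general type}
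\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the Hilbert scheme of rational curves of any sufficiently large degree on a general prime Fano threefold is of general type. This holds in all ten families, including the rational threefolds of degree $22$. The proof specializes the Hilbert scheme to a finite cover of a space of rational plane curves, whose canonical forms are controlled by a valuative estimate. As applications, we show that a very general prime Fano threefold is not rationally simply connected, and that its Abel--Jacobi maps have fibers of general type in large degree.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a prime Fano threefold, that is, a smooth complex Fano threefold with $\Pic(X)=\Z K_X$. Its degree is $(-K_X)^3=2g-2$ with $g\in\{2,\dots,10,12\}$, and each genus $g$ gives one irreducible family \cite{IP99}. For $d\geq4$, let
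\[
\bH_d(X)\subset \Hilb_{dt+1}(X)
\]
be the closure of the locus of smooth rational curves of degree $d$ that are very free, that is, have ample normal bundle. By a theorem of Burke and Jovinelly \cite[Theorem 1.1]{BJ22}, it is irreducible of dimension $d$. We study its birational type.

For general $X$ of degree $22$, the space of conics is $\PP^2$ \cite{KPS18}. Chung and Lee \cite{CL26} identified $\bH_4(X)$ with $\mathrm{Gr}(2,4)$, $\bH_5(X)$ with a $\PP^3$-bundle over $\PP^2$, and $\bH_6(X)$ with a blow-up of a Kronecker moduli space. All these varieties are rational, and their construction stops at $d=6$. The results in index two point in the same direction. Fanelli, Gruson and Perrin \cite{FGP19} proved unirationality in every degree on the quintic del Pezzo threefold. The maximal rationally connected (MRC) fibration is given by the Abel--Jacobi map for very free curves of large degree on an intersection of two quadrics \cite{Cas04}, and for curves of degree at most five on a cubic threefold \cite{HRS02}. In the opposite direction, Starr \cite{Sta03} studied the Kodaira dimension for hypersurfaces whose dimension is large compared with the degree of the curves; see also \cite{Gla24}, and see \cite{BS08,Beh12} for non-uniruledness results on hypersurfaces.

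We determine the Kodaira dimension of $\bH_d(X)$ for all large $d$.

\begin{theorem}[Proposition \ref{prop-22} and Proposition \ref{prop-lower}]\label{thm-main}
There is an integer $d_0$ with the following property. Let $d\geq d_0$, and let $X$ be a general prime Fano threefold of any genus $g\in\{2,\dots,10,12\}$. Then $\bH_d(X)$ is of general type.
\end{theorem}

Here ``general'' refers to a dense open set of threefolds that may depend on $d$, so a very general $X$ satisfies the conclusion for all $d\geq d_0$ at once. In degree $22$, the threefold is rational and has trivial intermediate Jacobian. Even so, rational parametrizations such as those of \cite{CL26} exist in only finitely many degrees.

The approach of \cite{Sta03} requires control of the singularities of the space of stable maps. On a prime Fano threefold this space does not even have the expected dimension, because of multiple covers of lines. We argue by specialization instead, in the spirit of \cite{Kol95}. By Takayama's semicontinuity theorem \cite{Tak07}, it suffices to find one component of general type in one degeneration of $\bH_d(X)$. The classical projections reduce every genus to $g=12$. A threefold of genus $12$ degenerates to the anticanonical model of the blow-up of $\PP^3$ along a rational quintic, and we degenerate the quintic to a conic and three lines. One component $V$ of the limit then parametrizes solutions in binary forms of
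\begin{equation}\label{eq-factor}
a_1b_2-a_2b_1=g_1h_1,\qquad b_1b_2-c^2a_1a_2=g_2h_2 .
\end{equation}
Each equation separately yields logarithmic forms on $V$ whose Jacobians are Cauchy determinants. Averaging over the two equations, which is a valuative version of the Cauchy--Schwarz inequality, bounds the order of a canonical form along every divisor over $V$. No resolution of $V$ has to be constructed.

\begin{corollary}\label{cor-main}
Let $X$ be a very general prime Fano threefold of genus $g$, and let $d\geq d_0$.
\begin{enumerate}
\item The variety of curves in $\bH_d(X)$ through two general points of $X$ has all its components of general type. In particular, $X$ is not rationally simply connected.
\item The components of a general fiber of the Abel--Jacobi map $\bH_d(X)\dashrightarrow J(X)$ are of general type. In particular, this map is not the MRC fibration if $d>\dim J(X)$.
\end{enumerate}
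\end{corollary}

The generality of $X$ cannot be dropped (Remark \ref{rem-aut}). The value of $d_0$ given by the proof is very large, and we do not determine the best one.

\subsection{Organization of the paper}
Section \ref{sec-prelim} collects facts on specialization, smoothings and valuations. Section \ref{sec-plane} proves that $V$ is of general type. Section \ref{sec-22} deduces Theorem \ref{thm-main} in degree $22$, and Section \ref{sec-lower} in the other degrees. Corollary \ref{cor-main} is proved in Section \ref{sec-app}.

\section{Preliminaries}\label{sec-prelim}
We work over $\C$. A variety is of general type if a smooth projective model of it is. For a real number $x$, we write $x_+=\max(x,0)$ and $x_-=\max(-x,0)$.

\subsection{Specialization}
Takayama's theorem \cite[Theorem 1.2]{Tak07} concerns a projective surjective morphism with connected fibers from a variety to a smooth curve. It says that, for each $m\geq 1$, the sum of the $m$-th plurigenera of the components of any fiber is at most the $m$-th plurigenus of a general fiber. Plurigenera are computed on smooth models.

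\begin{lemma}\label{lem-spec}
Let $\mc M\to S$ be a projective surjective morphism of irreducible varieties, with $S$ smooth. Suppose that some fiber has a component $Z$ of general type of dimension $\dim\mc M-\dim S$. Then all components of a general fiber are of general type.
\end{lemma}
\begin{proof}
Choose a smooth irreducible curve $T\subset S$ through the image of $Z$ and a very general point. By dimension, $Z$ lies in a component of $\mc M_T$ dominating $T$. Apply Takayama's theorem to the Stein factorization of the normalization of this component. It follows that the geometric generic fiber of $\mc M\to S$ has a component of general type. Its components are conjugate, and being of general type spreads out to an open subset of $S$.
\end{proof}

\begin{definition}
A smooth quasi-projective threefold $Y$ has property $(G_d)$ if the variety of very free smooth complete rational curves $C\subset Y$ with $-K_Y\cdot C=d$ has a component of general type.
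\end{definition}

A general deformation of a free curve avoids any given closed subset of codimension two \cite[II.3.7]{Kol96}. Hence $(G_d)$ is unaffected by removing such a subset. It also passes from an open subset to the whole threefold.

\begin{lemma}\label{lem-deform}
Let $\mc X\to S$ be a flat projective family of threefolds over a smooth irreducible variety, with smooth general fiber. If the smooth locus of one fiber has property $(G_d)$, then so does a general fiber.
\end{lemma}
\begin{proof}
At a very free curve in the smooth locus of a fiber, the relative Hilbert scheme is smooth over $S$ of relative dimension $d$. Being very free is an open condition. Apply Lemma \ref{lem-spec} to the component containing the given family.
\end{proof}

\subsection{Weak Fano threefolds and their smoothings}
Call a smooth projective threefold $Y$ \emph{small of genus $g$} if it has Picard number two, $-K_Y$ is primitive, nef and not ample, $(-K_Y)^3=2g-2>0$, and the morphism to the anticanonical model contracts only finitely many curves. We use the following known examples.

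\begin{proposition}[{\cite[Theorem 1.2, type (I)]{Pro16}, \cite{BL12}, \cite[Sections 4.3--4.5]{IP99}}]\label{prop-small}
Let $X$ be a general prime Fano threefold of genus $g$.
\begin{enumerate}
\item The blow-up of $\PP^3$ along a general smooth rational quintic is small of genus $12$.
\item If $g=12$, the blow-up of $X$ along a general line is small of genus $10$.
\item If $g\geq10$, the blow-up of $X$ along a general conic is small of genus $g-3$.
\item If $g\geq6$, the blow-up of $X$ at a general point is small of genus $g-4$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem-smooth}
If a small threefold $Y$ of genus $g$ has property $(G_d)$, then $\bH_d(X)$ is of general type for a general prime Fano threefold $X$ of genus $g$.
\end{lemma}
\begin{proof}
The anticanonical model $X_0$ of $Y$ is a Gorenstein terminal Fano threefold with $\Pic(X_0)=\Z K_{X_0}$, and its smooth locus has property $(G_d)$. Every Gorenstein terminal Fano threefold has a smoothing \cite{Nam97}, and the smoothing preserves the Picard group and the canonical class \cite{JR11}. By Lemma \ref{lem-deform}, some prime Fano threefold of genus $g$ has property $(G_d)$. These threefolds are unobstructed and form one irreducible family, so the same lemma gives $(G_d)$ for a general one. Finally, $\bH_d(X)$ is irreducible.
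\end{proof}

\subsection{Valuations and discs}\label{subsec-val}
Let $K$ be the function field of an $N$-dimensional variety, and let $v=\ord_E$ for a prime divisor $E$ on a smooth model. For a nonzero rational $N$-form $\omega$, put
\[
A(\omega)\coloneqq\ord_E(\omega)+1 .
\]
We have $A(\sigma\omega)=v(\sigma)+A(\omega)$, and we use this as a definition when $\sigma$ is a fractional power of a rational function. Extend $v$ to $\overline K$. On a finite extension of $K$ we have $v=\frac1e\ord_{E'}$, and we put $A=\frac1e(\ord_{E'}+1)$. This is consistent by the ramification formula. A wedge of logarithmic differentials has at most a simple pole, so
\begin{equation}\label{eq-log}
A(\dd f_1\wedge\dots\wedge \dd f_N)\geq v(f_1)+\dots+v(f_N).
\end{equation}
The left side is strictly positive if all $v(f_i)\geq0$, since the form is then regular.

Fix a finite set $\Sigma\subset\overline K$ on which $v\geq0$. A \emph{disc} $S$ of depth $\rho>0$ and center $p\in\Sigma$ is the set $\{q\in\Sigma: v(q-p)\geq\rho\}$, together with the real number $\rho$. For a function $F$ on discs, put
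\[
\int F\coloneqq\int_0^\infty\ \sum_{\operatorname{depth}S=\rho}F(S)\,\dd\rho .
\]
If $P\in\overline K[s]$ has its roots in $\Sigma$, let $m_P(S)$ be the number of its roots in $S$, counted with multiplicity. We identify a subset of $\Sigma$ with the monic polynomial having these roots. Let $\Delta(P)$ be the Vandermonde product of the roots of $P$. For coprime monic $P,Q$, and for squarefree $P$, respectively,
\begin{equation}\label{eq-res}
v(\Res(P,Q))=\int m_Pm_Q,\qquad v(\Delta(P))=\int\binom{m_P}2 .
\end{equation}
The disc $S$ has the Gauss valuation $v_S(\sum_j c_j(s-p)^j)=\min_j(v(c_j)+j\rho)$. For monic $P$ we have $v_S(P)=\int_{\geq S}m_P$, where the integral runs over the discs with center $p$ and depth at most $\rho$.

Two discs are nested or disjoint. We can therefore order $\Sigma$ so that every disc is an interval, and we fix such an order.

\begin{lemma}\label{lem-tree}
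Let $T\subset\Sigma$ and $f_1,f_2\in\overline K$ together form a transcendence basis. Then
\[
A\Bigl(\frac{\dd f_1}{f_1}\wedge\frac{\dd f_2}{f_2}\wedge\bigwedge_{p\in T}\dd p\Bigr)\geq\int(m_T-1)_+ .
\]
\end{lemma}
\begin{proof}
List $T$ in order as $p_1,p_2,\dots$, and apply \eqref{eq-log} to $f_1,f_2,p_1$ and the differences $p_{j+1}-p_j$. A disc contains exactly $(m_T-1)_+$ consecutive pairs.
\end{proof}

\begin{lemma}\label{lem-pencil}
Let $P,Q,R$ be pairwise coprime monic polynomials of degree $l$ with roots in $\Sigma$. Suppose that $uP-Q=(u-1)R$ with $u\neq0,1$.
\begin{enumerate}
\item We have $l\,v(u)=\int m_R(m_Q-m_P)$.
\item For every disc $S$, we have $\int_{\geq S}\bigl(m_R-\min(m_P,m_Q)\bigr)\geq-v(u-1)_+$.
\item On all but finitely many discs, $m_P\neq m_Q$ implies $m_R\in\{m_P,m_Q\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $uP=Q$ at the roots of $R$, which gives (1). For (2), use
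\[
v(u-1)+v_S(R)\geq\min(0,v(u))+\min(v_S(P),v_S(Q))
\]
and $v(u-1)-\min(0,v(u))=v(u-1)_+$. For (3), fix the center and vary the depth in an interval on which $m_P\neq m_Q$ and $m_R$ are constant. The functions $v_S(uP)$ and $v_S(Q)$ have different slopes, so they agree at most once. Away from that point, $v_S((u-1)R)$ locally equals one of them. Now compare slopes.
\end{proof}

\section{The plane case}\label{sec-plane}
Every large integer can be written as
\[
d=4n+3r-1,\qquad r\in\{6,7,8,9\}.
\]
Put $k\coloneqq r-6$. Consider binary forms $a_1,a_2$ of degree $n$, $b_1,b_2$ of degree $n+r$, and $c$ of degree $r$. They define a rational plane curve
\[
\varphi=(a_1b_2:a_2b_1:ca_1a_2)\colon\PP^1\longrightarrow\PP^2
\]
with multiplicity $n$ at two fixed points of the conic $x_0x_1=x_2^2$. Its intersection with the line $x_0=x_1$ and its residual intersection with the conic are given by
\[
\ell_1\coloneqq a_1b_2-a_2b_1,\qquad \ell_2\coloneqq b_1b_2-c^2a_1a_2,
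\]
of degrees $n_1\coloneqq2n+r$ and $n_2\coloneqq2n+2r$. We consider the factorizations $\ell_i=g_ih_i$ of \eqref{eq-factor} with
\[
\deg g_1=n+3,\qquad \deg h_1=n+3+k,\qquad \deg g_2=\deg h_2=n+r .
\]
Let $V$ be any component of the space of triples $(\varphi,\operatorname{div}g_1,\operatorname{div}g_2)$, modulo $\mathrm{PGL}_2$, that dominates the space of curves $\varphi$. Only its birational class matters. Its dimension is $d$.

\begin{theorem}\label{thm-plane}
For all sufficiently large $n$, the variety $V$ is of general type.
\end{theorem}

\subsection{Factorizations and canonical forms}
Write $c=\lambda_1\cdots\lambda_r$ with $\lambda_j$ linear, and call the roots of $c$ the \emph{marks}. Let $W\to V$ be a component of the cover obtained by ordering the marks. Let $\widehat W$ be the corresponding space before division by $\mathrm{PGL}_2$. It is a component of the space of tuples $(a_i,b_i,\lambda_j,g_i,h_i)$ modulo the torus generated by the following subgroups:
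\begin{itemize}
\item $T_i$ multiplies $a_i,b_i,h_1,h_2$ by $t$, for $i=1,2$;
\item $T_i'$ multiplies $g_i$ by $t$ and $h_i$ by $t^{-1}$, for $i=1,2$;
\item $T_j''$ multiplies $\lambda_j,b_1,b_2,h_1$ by $t$ and $h_2$ by $t^2$, for $1\leq j\leq r$.
\end{itemize}
Let $\Omega$ be the constant volume form on the space of $(a_i,b_i,\lambda_j)$, contracted with the vector fields of the $T_i$ and the $T_j''$. Put
\[
\omega_0\coloneqq\frac{\Omega}{\Res(g_1,h_1)\Res(g_2,h_2)} .
\]
This form is $\mathrm{SL}_2$-invariant. Its weight under $T_i$ is $(2n+r+2)-(n+3)-(n+r)=-1$. Its weights under $T_1'$ and $T_2'$ are $-k$ and $0$. Its weight under $T_j''$ is $2+2(n+r+1)-(n+3)-2(n+r)=1-n$. Call an $\mathrm{SL}_2$-invariant rational function $\sigma$ \emph{admissible} if it has the opposite weights. Then $\sigma\omega_0$ is an invariant top form on $\widehat W$. Dividing by the invariant volume form of $\mathrm{PGL}_2$ gives a rational canonical form on $W$.

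To compute on $\widehat W$, take an affine coordinate $s$ and use the torus to make $a_i,g_i,\lambda_j$ monic. Let $\beta_i$ be the leading coefficient of $b_i$, and set $u_1\coloneqq\beta_2/\beta_1$ and $u_2\coloneqq\beta_1\beta_2$. Let $P_1,Q_1,P_2,Q_2,R_i$ be the monic scalar multiples of $a_1b_2$, $a_2b_1$, $b_1b_2$, $c^2a_1a_2$, $\ell_i$, respectively. Then
\begin{equation}\label{eq-pencil}
u_iP_i-Q_i=(u_i-1)R_i .
\end{equation}
Let $\mc P$ be the set of roots of $a_1a_2b_1b_2c$. Together with $u_1,u_2$, it is a transcendence basis of the algebraic closure of $\C(\widehat W)$. Up to a nonzero constant,
\begin{equation}\label{eq-omega}
\Omega=u_2^{\,n+r+1}\Delta(a_1)\Delta(a_2)\Delta(b_1)\Delta(b_2)\,\eta,\qquad
\eta\coloneqq\frac{\dd u_1}{u_1}\wedge\frac{\dd u_2}{u_2}\wedge\bigwedge_{p\in\mc P}\dd p .
\end{equation}
Let $\Sigma$ consist of $\mc P$ and the roots of $R_1R_2$. All these roots are distinct.

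In the next two subsections, $v$ is a divisorial valuation of $\C(\widehat W)$ such that
\begin{equation}\label{eq-frame}
v\geq0\text{ on }\Sigma,\quad\text{and every disc contains at most $r/2$ marks.}
\end{equation}
We write $\varepsilon_i\coloneqq v(u_i-1)_+$. On discs we use the functions
\[
w\coloneqq m_{a_1}+m_{a_2}+m_{b_1}+m_{b_2},\qquad z\coloneqq m_c .
\]

\subsection{Logarithmic forms}
Define a function on discs by
\begin{equation}\label{eq-Theta}
\Theta\coloneqq\sum_{x\in\{a_1,a_2,b_1,b_2\}}\binom{m_x}2
+\frac14\sum_{i=1}^2\sum_{\iota}\left[\binom{m_{R_i}}2-2m_{g_i}m_{h_i}-\binom{\iota_i}2+(w+z-\iota_i+m_{R_i}-1)_+\right].
\end{equation}
The inner sum has two terms, $\iota=\lfloor w/2\rfloor$ and $\iota=\lceil w/2\rceil$, and we put $\iota_1=\iota$ and $\iota_2=\iota+z$. The function $\Theta$ vanishes on discs with one element.

\begin{lemma}\label{lem-cauchy}
We have
\[
A(\omega_0)\geq\frac{r-1}2v(u_2)-\frac k4|v(u_1)|+\Bigl(1+\frac k2\Bigr)\varepsilon_1+\varepsilon_2+\int\Theta .
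\]
The inequality is strict if, for some $j$, we have $v(u_j)=\varepsilon_j=0$ and $v(u_j-\gamma)>0$ for an element $\gamma$ algebraic over $\C(\mc P)$.
\end{lemma}
\begin{proof}
Distribute the $2n_1$ roots of $a_1a_2b_1b_2$, in order, alternately into two sets $J$ and $J'$. In every disc, one set has $\lfloor w/2\rfloor$ elements and the other has $\lceil w/2\rceil$. For $i=1$, let $I$ be $J$ or $J'$. For $i=2$, let $I$ be $J$ or $J'$ together with all the marks. In both cases $|I|=n_i$, and the product of the two choices of $I$ is $P_iQ_i$.

Fix $i$, and write $P_i/Q_i=\prod_{p\in\mc P}(s-p)^{\nu_p}$. Note that $\nu_p\neq0$ for $p\in I$. At a root $q$ of $R_i$, differentiating $u_iP_i(q)/Q_i(q)=1$ gives
\[
\frac{(u_i-1)R_i'(q)}{Q_i(q)}\,\dd q=\sum_{p\in\mc P}\frac{\nu_p\,\dd p}{q-p}-\frac{\dd u_i}{u_i}.
\]
Cauchy's formula says that $\det\bigl(1/(q-p)\bigr)_{q,\,p\in I}=\pm\Delta(I)\Delta(R_i)/\Res(I,R_i)$. Hence, up to a nonzero constant,
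\begin{equation}\label{eq-jac}
\eta_I\coloneqq\frac{\dd u_1}{u_1}\wedge\frac{\dd u_2}{u_2}\wedge\bigwedge_{R_i(q)=0}\dd q\wedge\bigwedge_{p\in\mc P\setminus I}\dd p
=\frac{\Res(Q_i,R_i)\,\Delta(I)}{(u_i-1)^{n_i}\Delta(R_i)\Res(I,R_i)}\,\eta .
\end{equation}
Apply Lemma \ref{lem-tree}, with $f_j=u_j-1$ if $\varepsilon_j>0$ and $f_j=u_j$ otherwise. This gives
\begin{equation}\label{eq-etaI}
A(\eta_I)\geq\varepsilon_1+\varepsilon_2+\int(w+z-m_I+m_{R_i}-1)_+ .
\end{equation}
By Lemma \ref{lem-pencil}(1), the average of $v(\Res(I,R_i))-v(\Res(Q_i,R_i))$ over the two choices of $I$ is $-\frac{n_i}2v(u_i)$. Put
\[
\theta_i\coloneqq v\bigl((u_i-1)^2/u_i\bigr)=2\varepsilon_i-|v(u_i)| .
\]
We combine \eqref{eq-jac} with \eqref{eq-etaI} and average over the four pairs $(i,I)$:
\[
A(\eta)\geq\varepsilon_1+\varepsilon_2+\sum_i\frac{n_i}4\theta_i
+\frac14\sum_{i,\iota}\int\left[\binom{m_{R_i}}2-\binom{\iota_i}2+(w+z-\iota_i+m_{R_i}-1)_+\right].
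\]
The leading coefficients of $h_1$ and $h_2$ are $\beta_2-\beta_1$ and $u_2-1$. The square of the $i$-th one is $u_2(u_i-1)^2/u_i$, so
\[
v(\Res(g_i,h_i))=\frac{\deg g_i}2\bigl(v(u_2)+\theta_i\bigr)+\int m_{g_i}m_{h_i}.
\]
Together with \eqref{eq-omega}, this yields
\[
A(\omega_0)\geq\frac{r-1}2v(u_2)+\frac k4\theta_1+\varepsilon_1+\varepsilon_2+\int\Theta,
\]
which is the first assertion.

For the second, take $i\neq j$. The differentials in $\eta_I$ other than $\dd u_j$ span the differentials of the algebraic closure of $\C(\mc P,u_i)$. We may therefore replace $\dd u_j$ by $\dd(u_j-\gamma)$ without changing $\eta_I$. Taking $f_j=u_j-\gamma$ improves \eqref{eq-etaI} by $v(u_j-\gamma)>0$.
\end{proof}

To estimate $\Theta$, introduce
\begin{gather*}
\delta_1=m_{a_1}+m_{b_2}-m_{a_2}-m_{b_1},\qquad
\delta_2=m_{b_1}+m_{b_2}-m_{a_1}-m_{a_2},\\
\delta_3=m_{a_1}+m_{b_1}-m_{a_2}-m_{b_2},\qquad e_i=m_{g_i}-m_{h_i}.
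\end{gather*}
Thus $m_{P_1}-m_{Q_1}=\delta_1$ and $m_{P_2}-m_{Q_2}=\delta_2-2z$. Let $\bar w\in\{0,1\}$ be the parity of $w$, which is also the parity of each $\delta_j$. Put
\[
D\coloneqq\tfrac18(\delta_1^2+\delta_2^2+\delta_3^2-\bar w),\qquad
t_i\coloneqq\tfrac14(e_i^2+m_{R_i}),\qquad t\coloneqq t_1+t_2 .
\]
Then $D\geq\frac18(\delta_1^2+\delta_2^2)$, and $D=0$ exactly when $m_{a_1}=m_{a_2}=m_{b_1}=m_{b_2}$. Otherwise $D\geq\frac14$, and $D\geq\frac12$ if $w$ is even. Also $t_i\geq\frac12$ whenever $m_{R_i}>0$.

We have the identities
\[
\binom{m_{R_i}}2-2m_{g_i}m_{h_i}+m_{R_i}=2t_i,\qquad 4\sum_xm_x^2=w^2+\delta_1^2+\delta_2^2+\delta_3^2,
\]
and the two values of $\iota^2$ have average $(w^2+\bar w)/4$. Replacing the positive part in \eqref{eq-Theta} by its argument therefore gives
\begin{equation}\label{eq-lower}
\Theta\geq D+t+\frac{(1-z)w}4-\frac{z^2-3z+4}4 .
\end{equation}

\begin{lemma}\label{lem-small}
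On all but finitely many discs with $z\leq1$, the following hold.
\begin{enumerate}
\item $\Theta\geq0$.
\item If $Dt>0$, then $\Theta\geq\frac13(D+t)$.
\item If $w,t_1,t_2>0$, then $\Theta>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $w\leq1$. In \eqref{eq-Theta}, the index $i=1$ contributes $\frac{wz}4$ if $t_1=0$, and $t_1+\frac w4+\frac z2-\frac12$ otherwise. The index $i=2$ contributes $-\frac{wz}4$ if $t_2=0$, and $t_2+\frac w4-\frac{wz}4-\frac12$ otherwise. Hence
\[
\Theta\geq\sum_{i:\,t_i>0}\Bigl(t_i-\frac12+\frac w4\Bigr)\geq0 .
\]
If $w=0$, then $D=0$ and there is nothing more to prove. If $w=1$, then $D=\frac14$ and $\Theta\geq t/2$, which gives (2) and (3).

Suppose now that $w\geq2$. By \eqref{eq-lower}, $\Theta\geq D+t-\frac12$. This proves all three assertions when $t>0$. It remains to prove (1) when $t=0$. If $z=0$, then $\Theta\geq D+\frac w4-1\geq0$, because $D\geq\frac12$ for $w=2$ and $D\geq\frac14$ for $w=3$. If $z=1$, then $m_{Q_2}>0=m_{R_2}$. By Lemma \ref{lem-pencil}(3), either $m_{P_2}=m_{Q_2}$ or $m_{P_2}=0$. Thus $\delta_2=2$ or $\delta_2=-w$. In both cases $D\geq\frac12$, so $\Theta\geq0$.
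\end{proof}

\subsection{The main estimate}
Put
\[
\mu\coloneqq\min(0,v(\beta_1))+\min(0,v(\beta_2)),\qquad M\coloneqq m_{b_1}+m_{b_2}+k\,m_{g_1}.
\]

\begin{proposition}\label{prop-estimate}
There is an absolute constant $C$ such that the following hold whenever $n\geq4050$ and $v$ satisfies \eqref{eq-frame}.
\begin{enumerate}
\item $A(\omega_0)+\mu+\frac1r\int_{z\geq2}zM\geq-C\,v(\Delta(c))$.
\item If $v(\Delta(c))=0$, then $A(\omega_0)+\mu\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the leading coefficients.} Let $\psi\coloneqq\sum_{i=1}^2m_{R_i}|\delta_i|/n_i$. Since $m_{Q_2}-m_{P_2}\geq-\delta_2$, Lemma \ref{lem-pencil}(1) gives
\begin{equation}\label{eq-psi}
|v(u_1)|+v(u_2)_-\leq\int\psi .
\end{equation}
We also have $\mu\geq-v(u_2)_--\frac12|v(u_1)|$. As $r\leq9$, Lemma \ref{lem-cauchy} implies
\begin{equation}\label{eq-step1}
A(\omega_0)+\mu\geq v(u_2)_++\Bigl(1+\frac k2\Bigr)\varepsilon_1+\varepsilon_2+\int(\Theta-5\psi).
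\end{equation}

\emph{Step 2: discs with $z\leq1$.} The function $\psi$ vanishes unless $Dt>0$. Since $m_{R_i}\leq n_i$ and $n_i\geq90^2$, we have
\[
\frac{5m_{R_i}|\delta_i|}{n_i}\leq\frac{|\delta_i|\sqrt{m_{R_i}}}{18}\leq\frac16\Bigl(\frac{\delta_i^2}8+\frac{m_{R_i}}4\Bigr).
\]
By Lemma \ref{lem-small}, it follows that $5\psi\leq\Theta/2$ on almost all these discs.

\emph{Step 3: discs with $z\geq2$.} Here we use only $\psi\leq|\delta_1|+|\delta_2|$. Put $y_i\coloneqq m_{R_i}-w/2$. From \eqref{eq-lower}, $2M=w+\delta_2+k(m_{R_1}+e_1)$ and $r=k+6$, we obtain
\begin{align*}
\Theta+\frac zrM\geq{}&D+\frac{e_1^2}4+\frac z{2r}(\delta_2+ke_1)-\frac{z^2-3z+4}4\\
&+\Bigl(\frac14-\frac z{2r}\Bigr)(w+m_{R_1}+m_{R_2})+\frac z{2r}\bigl((k+1)y_1+y_2\bigr).
\end{align*}
The first term on the second line is nonnegative by \eqref{eq-frame}. To treat the last term, note that $\min(m_{P_i},m_{Q_i})\geq(w-|\delta_i|)/2$. For each mark, apply Lemma \ref{lem-pencil}(2) to the deepest disc containing it and another mark, if there is one. Summing over the marks gives
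\[
\int_{z\geq2}zy_i\geq-r\varepsilon_i-\frac12\int_{z\geq2}z|\delta_i| .
\]
Now $z$ and $k$ are bounded, and $D+e_1^2/4\geq(\delta_1^2+\delta_2^2+e_1^2)/8$. This quadratic form absorbs the remaining terms, which are linear in $|\delta_1|,|\delta_2|,|e_1|$, up to an absolute constant $C$. Since $\int_{z\geq2}1\leq v(\Delta(c))$ by \eqref{eq-res}, we get
\[
\int_{z\geq2}\Bigl(\Theta-5\psi+\frac zrM\Bigr)\geq-\frac{k+1}2\varepsilon_1-\frac12\varepsilon_2-C\,v(\Delta(c)).
\]
With \eqref{eq-step1} and Step 2, this gives
\begin{equation}\label{eq-total}
A(\omega_0)+\mu+\frac1r\int_{z\geq2}zM+C\,v(\Delta(c))\geq v(u_2)_++\frac{\varepsilon_1+\varepsilon_2}2+\frac12\int_{z\leq1}\Theta\geq0,
\end{equation}
and (1) follows.

\emph{Step 4: strictness.} Assume that $v(\Delta(c))=0$, so that $z\leq1$ on every disc. By \eqref{eq-total}, $A(\omega_0)+\mu$ is a nonnegative integer. Suppose that it is zero. Then equality holds in Lemma \ref{lem-cauchy}. Moreover, $v(u_2)\leq0$, $\varepsilon_1=\varepsilon_2=0$, and $\Theta=0$ on almost all discs. By Step 2 and \eqref{eq-psi}, we get $v(u_1)=v(u_2)=0$. Thus $u_i$, $u_i-1$ and $\beta_i$ are units, $\mu=0$, and \eqref{eq-pencil} can be reduced modulo $v$.

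We claim that the reductions $\overline P_i$ and $\overline Q_i$ are coprime. A common root is also a root of $\overline R_i$, so $w,t_i>0$ on the corresponding discs of small depth. If $D>0$ there, then $\Theta>0$ by Lemma \ref{lem-small}(2). If $D=0$, the root is common to the monic reductions of $a_1,a_2,b_1,b_2$. Then $t_1,t_2>0$, and $\Theta>0$ by Lemma \ref{lem-small}(3). Both are impossible, which proves the claim.

Consequently, the discriminant in $s$ of $UP_i-Q_i$ is a polynomial in $U$ over $\C[\mc P]$ with nonzero reduction. If $\overline R_i$ had a multiple root, this reduction would vanish at $\overline u_i$. Some root $\gamma$ of the discriminant would then satisfy $v(u_i-\gamma)>0$, and Lemma \ref{lem-cauchy} would be strict. Hence $\overline R_1$ and $\overline R_2$ are squarefree, and both $\Res(g_i,h_i)$ are units.

It follows that $A(\omega_0)=A(\Omega)$. But $\Omega$ is the wedge of the differentials of the nonconstant coefficients of $a_i,b_i,\lambda_j$, and all these have $v\geq0$. So $A(\Omega)>0$, a contradiction.
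\end{proof}

\subsection{The Kodaira dimension of $V$}
\begin{proof}[Proof of Theorem \ref{thm-plane}]
Let $\mc Q=(\PP^1)^r/\!/\mathrm{SL}_2$ with the symmetric linearization. The invariant $\Delta(c)=\prod_{i<j}\det(\lambda_i,\lambda_j)$ defines an ample effective $\Q$-Cartier $\Q$-divisor $\mc D$ on $\mc Q$. The cover $W\to V$ is Galois with group $G\subset\mathfrak S_r$. Choose $W$ smooth, projective and $G$-equivariant, such that the marks define a morphism $\pi\colon W\to\mc Q$.

Let $E\subset W$ be a prime divisor, and consider the stable reduction along $E$ of the $r$-pointed line. Its dual tree has a vertex such that each direction from it carries at most $r/2$ marks. Choose three marks in different directions from this vertex. They give a birational identification of $\widehat W$ with $W\times\mathrm{PGL}_2$. Let $v$ be the valuation of $E\times\mathrm{PGL}_2$. The point $s=\infty$ is generic modulo $v$, so $v$ satisfies \eqref{eq-frame}. The marks have semistable reduction, so $v(\Delta(c))=\ord_E\pi^*\mc D$. For admissible $\sigma$, the form on $W$ defined by $\sigma\omega_0$ has order $A(\sigma\omega_0)-1$ along $E$.

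We first show that $K_W+m\pi^*\mc D$ is big for large $m$. Expand $a_i,b_i,g_1$ as polynomials in $\lambda_1,\lambda_2$. The coefficients are $\mathrm{SL}_2$-invariant. Let $\gamma_i$ be any coefficient of $a_i$ or $b_i$, and let $\gamma_0$ be a fixed coefficient of $g_1$. The product $\gamma_1\gamma_2\gamma_0^k$ has the required weights under the $T_i$ and $T_i'$. Its weights under the $T_j''$ fall short of the required ones by integers with sum $r(n-1)+2n+k(n+3)$, which is even. Multiplying by a Laurent monomial in the $\det(\lambda_i,\lambda_j)$ therefore gives an admissible function $\sigma$.

If $v(\Delta(c))=0$, then $v(\sigma)\geq\mu$. By Proposition \ref{prop-estimate}(2), these forms $\sigma\omega_0$ are regular outside $\pi^{-1}(\mc D)$. Their ratios and the map $\pi$ determine the plane curve $\varphi$, and so define a generically finite map. Hence $K_W+m\pi^*\mc D$ is big for large $m$.

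Next, consider
\[
\sigma_*\coloneqq\Res(c,\,b_1b_2g_1^k)^{1/r}\,\Delta(c)^\kappa,\qquad \kappa\coloneqq\frac{4n-8r+18}{r(r-1)} .
\]
It has the weights of an admissible function, so a power of $\sigma_*\omega_0$ is a rational pluricanonical form on $W$. We have
\[
v(\sigma_*)=v(u_2)+\frac1r\int zM+\kappa\,v(\Delta(c)),\qquad v(u_2)\geq\mu .
\]
The number $v(\Delta(c))$ is a nonnegative integer. Using Proposition \ref{prop-estimate}(2) when it is zero and Proposition \ref{prop-estimate}(1) otherwise, we find
\[
A(\sigma_*\omega_0)-1\geq(\kappa-C-1)\,v(\Delta(c))
\]
for every $E$. Thus $K_W-(\kappa-C-1)\pi^*\mc D$ is $\Q$-linearly equivalent to an effective divisor. Taking convex combinations with $K_W+m\pi^*\mc D$, we see that $K_W-x\pi^*\mc D$ is big for every rational $x<\kappa-C-1$.

It remains to descend to $V$. Since $r\geq5$, the group $\mathfrak S_r$ acts faithfully on $\mc Q$. Choose an effective Cartier divisor on $\mc Q/\mathfrak S_r$ whose pullback $B$ to $\mc Q$ contains all points with nontrivial stabilizer. It depends only on $r$, whereas $\kappa\to\infty$ with $n$. Hence $K_W-\pi^*B$ is big for large $n$. Its ring of $G$-invariant sections then has transcendence degree $d+1$.

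Each invariant section is a rational pluricanonical form on $V$. Let $v'$ be the valuation of a prime divisor on a smooth projective model of $V$, and let $e$ be its ramification index in $\C(W)$. The corresponding fractional canonical form has $A\geq\frac1e+v'(B)$. If $e>1$, the inertia group fixes the center on $\mc Q$, so $v'(B)$ is a positive integer. In both cases $A\geq1$. These forms are therefore regular, and $V$ is of general type.
\end{proof}

\section{The degree-22 case}\label{sec-22}
\subsection{Curves secant to a degenerate quintic}
In $\PP^3$, consider the conic and the three lines
\begin{gather*}
Q=\{x_3=0,\ x_0x_1=x_2^2\},\qquad L_1=\{x_0=x_2=0\},\qquad L_2=\{x_1=x_2=0\},\\
L_3=\{x_0=x_1,\ x_3=x_0-x_2\}.
\end{gather*}
Each line meets $Q$ in one point. Gluing the lines to $Q$ at these three points gives a stable map $\Gamma_0\to\PP^3$ of genus zero and degree five. The lines $L_1$ and $L_2$ also meet at $o=(0:0:0:1)$, but they are not glued there.

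We lift a general point of $V$ to a space curve. Choose forms $\lambda$ and $\xi$, of degrees $1$ and $n+1$ and not both zero, such that
\begin{equation}\label{eq-linear}
g_1\ \text{ divides }\ F\coloneqq g_2\xi-\lambda a_1(b_2-ca_2).
\end{equation}
These are $n+3$ linear equations in $n+4$ unknowns. Set
\begin{equation}\label{eq-lift}
f=(f_0:f_1:f_2:f_3)\coloneqq(\lambda a_1b_2:\lambda a_2b_1:\lambda ca_1a_2:g_2\xi).
\end{equation}
The map $f$ sends the roots of $\lambda a_1$, $\lambda a_2$, $g_1$ and $g_2$ to $L_1$, $L_2$, $L_3$ and $Q$, respectively. Its degree $e$ and the number $N$ of these incidences satisfy
\begin{equation}\label{eq-count}
e=2n+r+1,\qquad N=4n+r+5,\qquad 4e-N=d .
\end{equation}
The root of $\lambda$ maps to $o$ and is counted twice.

\begin{lemma}\label{lem-lift}
The component $V$ can be chosen so that the following hold at its general point.
\begin{enumerate}
\item The solution $(\lambda,\xi)$ of \eqref{eq-linear} is unique up to scalar.
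\item The form $\lambda$ is coprime to $a_1a_2c\,\ell_1\ell_2\xi$, the form $\xi$ is coprime to $a_1a_2\ell_2$, and $F$ is coprime to $h_1$.
\item The curves $f$ pass through two general points of $\PP^3$.
\end{enumerate}
The resulting map $V\dashrightarrow\overline M_{0,0}(\PP^3,e)$ is generically injective.
\end{lemma}
\begin{proof}
Replace $(a_1,\xi)$ by $(\tau a_1,\tau\xi)$ for a parameter $\tau$. This does not change the shape of \eqref{eq-linear}, nor that of \eqref{eq-lift} after rescaling the coordinates of $\PP^3$. The forms to be factored become
\[
\ell_1=\tau a_1b_2-a_2b_1,\qquad \ell_2=b_1b_2-\tau c^2a_1a_2 .
\]
At $\tau=0$, take $g_2=b_2$ and $b_1=g_1b'$, with $a_1,a_2,b_2,c,g_1,b'$ general and $\deg b'=r-3$. Both $\ell_i$ are squarefree there, so the choice of factors is \'etale over the space of $(\tau,a_i,b_i,c)$. It extends to $\tau\neq0$ and determines a component $V$. By openness, it suffices to check (1)--(3) at $\tau=0$.

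There the map $(\lambda,\xi)\mapsto F=b_2\xi-\lambda a_1(b_2-ca_2)$ is injective, because $b_2$ is coprime to $ca_1a_2$. Its image is a linear system $\PP^{n+3}$. The $n+3$ general roots of $g_1$ lie on a unique member, which proves (1). A member has finitely many roots, so the assignment $g_1\mapsto[F]$ is generically finite, hence dominant. Therefore $(a_1,a_2,b_2,c,b',\lambda,\xi)$ is a general tuple. In particular, the two summands of $F$ are coprime, so $g_1$ is coprime to both. Since $\ell_1=-a_2g_1b'$ and $\ell_2=g_1b'b_2$, assertion (2) follows. For (3), we have
\[
\frac{f_2}{f_0}=\frac{ca_2}{b_2},\qquad\frac{f_3}{f_0}=\frac{\xi}{\lambda a_1},\qquad\frac{f_1}{f_0}=\frac{a_2g_1b'}{a_1b_2}.
\]
The values of these functions at two given points can be prescribed generically, by choosing first $c$ and $\xi$ and then $b'$.

Finally, $f$ determines $\varphi$ by projection from $o$. By (2), it also determines $g_2=\gcd(\ell_2,f_3)$ and $g_1=\gcd(\ell_1,f_3-f_0+f_2)$.
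\end{proof}

\subsection{Smoothing the quintic}
Fix $d_0$ such that Theorem \ref{thm-plane} applies to every $d\geq d_0$.

\begin{proposition}\label{prop-quintic}
For $d\geq d_0$, the blow-up of $\PP^3$ along a general smooth rational quintic has property $(G_d)$.
\end{proposition}
\begin{proof}
The space $\overline M_{0,0}(\PP^3,5)$ is irreducible \cite{FP97}. Hence $\Gamma_0\to\PP^3$ extends to a family of stable maps $\gamma\colon\Gamma\to\PP^3$ over a smooth pointed curve $(T,0)$ whose general member is a general smooth rational quintic.

Let $\mc I\to T$ parametrize a map $f\colon\PP^1\to\PP^3$ of degree $e$ together with $N$ distinct pairs $(p_j,q_j)$, where $p_j\in\PP^1$, $q_j$ is a smooth point of the fiber $\Gamma_t$, and $f(p_j)=\gamma(q_j)$. It is locally defined by $3N$ equations in a smooth variety of dimension $1+(4e+3)+2N$. By \eqref{eq-count}, all its components have dimension at least $d+4$.

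A general curve \eqref{eq-lift} gives a point of the fiber $\mc I_0$. Indeed, $a_1,a_2,c,\ell_1,\ell_2$ are squarefree and pairwise coprime. Together with Lemma \ref{lem-lift}(2), this shows that $f$ has no base point and that its $N$ incidences avoid the three nodes of $\Gamma_0$.

We claim that all nearby points $f'$ of $\mc I_0$ are of the same kind. The form $f_2'$ has simple roots, since $f_2$ does. Of the two points $p_j$ near the root of $\lambda$, one maps to $L_1$ and the other to $L_2$. Both are roots of $f_2'$, so they coincide. The incidences with $L_1$ and $L_2$ now show that $f_0',f_1',f_2'$ factor as in \eqref{eq-lift}. The incidences with $Q$ give a common factor $g_2$ of $\ell_2$ and $f_3'$. Those with $L_3$ give a factor $g_1$ of $\ell_1$ satisfying \eqref{eq-linear}. This proves the claim.

By Lemma \ref{lem-lift}(1), the fiber $\mc I_0$ has dimension $d+3$ at our point. A component of $\mc I$ through it therefore has dimension $d+4$ and dominates $T$. Let
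\[
\mc M\subset\overline M_{0,0}(\PP^3,e)\times T
\]
be the closure of the image of this component. A map $f$ meeting $\Gamma_t$ in a finite set admits only finitely many choices of the pairs, so $\dim\mc M=d+1$. By Lemma \ref{lem-lift}, the fiber $\mc M_0$ has a component birational to $V$. By Theorem \ref{thm-plane} and Lemma \ref{lem-spec}, every component $Z$ of a general fiber $\mc M_t$ is of general type, of dimension $d$.

Evaluation at two points of the curves in $\mc M$ has an irreducible image closure in $\PP^3\times\PP^3\times T$. This closure dominates $T$, and it contains the fiber over $0$ by Lemma \ref{lem-lift}(3). It is thus the whole space, and the curves of $Z$ pass through two general points.

Let $Y$ be the blow-up of $\PP^3$ along $\Gamma_t$. The strict transforms of these curves pass through two general points of $Y$, so a general one $\widetilde f$ is very free \cite[II.3.10]{Kol96}. Since $\Gamma_t$ is embedded, the $N$ points $p_j$ are distinct. Hence
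\[
-K_Y\cdot\widetilde f\leq4e-N=d .
\]
On the other hand, the space of unparametrized deformations of $\widetilde f$ has dimension $-K_Y\cdot\widetilde f$, and it contains a $d$-dimensional family. So equality holds, and $Z$ is birational to a component of the space of very free curves of degree $d$ on $Y$. The general member of such a component is embedded \cite[II.3.14]{Kol96}.
\end{proof}

\begin{proposition}\label{prop-22}
For $d\geq d_0$ and a general prime Fano threefold $X$ of degree $22$, the variety $\bH_d(X)$ is of general type.
\end{proposition}
\begin{proof}
Combine Proposition \ref{prop-quintic}, Proposition \ref{prop-small}(1) and Lemma \ref{lem-smooth}.
\end{proof}

\section{The lower-degree cases}\label{sec-lower}
\begin{proposition}\label{prop-lower}
Let $d\geq4$, and suppose that $\bH_d(X)$ is of general type for a general prime Fano threefold $X$ of genus $12$. Then the same holds in every genus $2\leq g\leq10$.
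\end{proposition}
\begin{proof}
Suppose that $X$ has property $(G_d)$, and let $Z\subset X$ be a point or a smooth curve. Then $X\setminus Z$ has property $(G_d)$, and so does the blow-up of $X$ along $Z$. By Proposition \ref{prop-small} and Lemma \ref{lem-smooth}, the conclusion passes from one genus to another along the following arrows:
\[
\begin{array}{ll}
\text{a line:}&12\to10,\\
\text{a conic:}&12\to9,\quad10\to7,\\
\text{a point:}&12\to8\to4,\quad10\to6\to2,\quad9\to5,\quad7\to3.
\end{array}
\]
Every genus is reached from $12$.
\end{proof}

Propositions \ref{prop-22} and \ref{prop-lower} prove Theorem \ref{thm-main}.

\section{Applications}\label{sec-app}
Rational simple connectedness requires, among other things, that the rational curves of large degree through two general points form a rationally connected variety; see \cite[Section 1]{FGP19}.

\begin{proof}[Proof of Corollary \ref{cor-main}]
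A general member of a covering family of subvarieties of a variety of general type is of general type. Indeed, after cutting down the base, the total space of the family is generically finite over the variety, and a big canonical class restricts to a big class on a general fiber. By Theorem \ref{thm-main}, this applies to $\bH_d(X)$.

The varieties of curves through two general points form a covering family and have dimension $d-4>0$. Their components are of general type, hence not rationally connected. This proves (1).

The fibers of the Abel--Jacobi map also form a covering family, and they have positive dimension if $d>\dim J(X)$. The MRC fibration of a variety of general type is birational, which proves (2).
\end{proof}

\begin{remark}\label{rem-aut}
Some smooth prime Fano threefolds of degree $22$, such as the Mukai--Umemura threefold, carry a nontrivial action of $\mathbb G_m$ or $\mathbb G_a$ \cite{KPS18}. A curve through two general points is not invariant, so the orbits make $\bH_d(X)$ uniruled for every $d\geq4$. Thus, for each $d\geq d_0$, the Kodaira dimension of $\bH_d(X)$ takes both values $d$ and $-\infty$ on the family of smooth threefolds of degree $22$.
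\end{remark}

\begin{thebibliography}{FGP19}
\bibitem[Beh12]{Beh12} R. Beheshti, \emph{Non-uniruledness results for spaces of rational curves in hypersurfaces}, Algebra Number Theory \textbf{6} (2012), 669--687.
\bibitem[BJ22]{BJ22} A. Burke and E. Jovinelly, \emph{Geometric Manin's conjecture for Fano 3-folds}, arXiv:2209.05517.
\bibitem[BL12]{BL12} J. Blanc and S. Lamy, \emph{Weak Fano threefolds obtained by blowing-up a space curve and construction of Sarkisov links}, Proc. Lond. Math. Soc. \textbf{105} (2012), 1047--1075.
\bibitem[BS08]{BS08} R. Beheshti and J. Starr, \emph{Rational surfaces in index-one Fano hypersurfaces}, J. Algebraic Geom. \textbf{17} (2008), 255--274.
\bibitem[Cas04]{Cas04} A.-M. Castravet, \emph{Rational families of vector bundles on curves}, Internat. J. Math. \textbf{15} (2004), 13--45.
\bibitem[CL26]{CL26} K. Chung and D.-W. Lee, \emph{Hilbert schemes of low-degree rational curves on a prime Fano threefold of degree $22$}, arXiv:2609.08176.
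\bibitem[FGP19]{FGP19} A. Fanelli, L. Gruson and N. Perrin, \emph{Rational curves on $V_5$ and rational simple connectedness}, arXiv:1901.06930.
\bibitem[FP97]{FP97} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 45--96.
\bibitem[Gla24]{Gla24} J. Glas, \emph{Canonical singularities on moduli spaces of rational curves via the circle method}, arXiv:2405.16648.
\bibitem[HRS02]{HRS02} J. Harris, M. Roth and J. Starr, \emph{Abel--Jacobi maps associated to smooth cubic threefolds}, arXiv:math/0202080.
\bibitem[IP99]{IP99} V. A. Iskovskikh and Yu. G. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. \textbf{47}, Springer, 1999.
\bibitem[JR11]{JR11} P. Jahnke and I. Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math. Z. \textbf{269} (2011), 1129--1136.
\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.
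\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KPS18]{KPS18} A. Kuznetsov, Yu. Prokhorov and C. Shramov, \emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Jpn. J. Math. \textbf{13} (2018), 109--185.
\bibitem[Nam97]{Nam97} Y. Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. \textbf{6} (1997), 307--324.
\bibitem[Pro16]{Pro16} Yu. Prokhorov, \emph{Singular Fano threefolds of genus 12}, Sb. Math. \textbf{207} (2016), 983--1009.
\bibitem[Sta03]{Sta03} J. Starr, \emph{The Kodaira dimension of spaces of rational curves on low degree hypersurfaces}, arXiv:math/0305432.
\bibitem[Tak07]{Tak07} S. Takayama, \emph{On the invariance and the lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. \textbf{16} (2007), 1--18.
\end{thebibliography}

\end{document}
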